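\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\su}{\mathbf u}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}

\title{Non-empty interior of typical fat Sierpinski gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an integer $M\ge1$ and a base $\beta>1$, the fat Sierpinski gasket $S_{\beta,M}$ consists of the sums $\sum_{i\ge1}d_i\beta^{-i}$ with digits in $\Omega_M=\{(i,j)\in\mathbb Z_{\ge0}^2:i+j\le M\}$. It has zero area if $\beta>\sqrt{\#\Omega_M}$. We prove that it is the closure of its interior for an open set of bases of full measure below
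\[
\beta_I(M)=\min_{a>0}\big(1^a+2^a+\cdots+(M+1)^a\big)^{1/(1+a)}.
\]
For these bases the points with a unique coding are nowhere dense in $S_{\beta,M}$ and form a set of dimension less than two. For the classical gasket $\beta_I(1)\approx1.7087$, whereas interior points were known only for bases up to about $1.55$. Broomhead, Montaldi and Sidorov conjectured in 2004 that the interior is non-empty below the golden ratio and empty above it. Our result confirms the first assertion for almost every base and disproves the second. For complex bases we obtain the sharp threshold for every digit set $D\subset\C$: the attractor has interior points for almost every $\beta$ with $1<|\beta|<\sqrt{\#D}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $M\in\N$ and put $\Omega_M=\{(i,j)\in\mathbb Z_{\ge0}^2:i+j\le M\}$. For $\beta>1$ the maps $f_{\beta,d}(x)=(x+d)/\beta$, $d\in\Omega_M$, have the attractor
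\[
S_{\beta,M}=\Big\{\sum_{i=1}^\infty\frac{d_i}{\beta^i}:\ d_i\in\Omega_M\Big\}\subset\R^2,
\]
which is called a \emph{fat Sierpinski gasket} when $\beta<M+1$. A sequence $(d_i)$ representing a point is a \emph{coding} of that point, and the points with exactly one coding form the \emph{univoque set} $U_{\beta,M}$.

Following Sidorov \cite{Sid} and Kong and Li \cite{KL}, Cai, Kong, Li and Zhang \cite{CKLZ} found for each $M\ge2$ the two bases at which $U_{\beta,M}$ becomes infinite and acquires positive dimension. Both lie in the range $\beta\le(M+2)/2$, where the gasket is a solid triangle, and their treatment of $U_{\beta,M}$ depends on this. For larger bases there are holes as well as overlaps, and the number of codings depends on how far the holes of one piece are covered by the other pieces. The first question is then whether $S_{\beta,M}$ has any interior points.

A volume count shows that $S_{\beta,M}$ has zero area if $\beta>\sqrt{\#\Omega_M}$. For $M=1$, Jordan and Pollicott \cite{JP} proved that the area is positive for almost every $\beta\le1.7085$. Using Hochman's theorem \cite{Ho2}, Shmerkin and Solomyak \cite{SS} extended this to all $\beta<\sqrt3$ outside a set of dimension zero. However, a planar self-similar set of positive area may have empty interior \cite{CJPPS}, and much less is known about the interior.

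\begin{theorem}[\cite{BMS}]\label{th:BMS}
Let $\beta_*\approx1.54369$ be the real root of $x^3-2x^2+2x-2$.
\begin{enumerate}[{\rm(i)}]
\item If $\beta\le\beta_*$, then $S_{\beta,1}$ has non-empty interior;
\item If $\beta=\frac{1+\sqrt5}2$, then $S_{\beta,1}$ has zero area.
\end{enumerate}
\end{theorem}

Hasselblatt and Plante \cite{HP,Pl} added some short intervals just above $\beta_*$; those in \cite{Pl} lie below $1.554$. On numerical evidence, Broomhead, Montaldi and Sidorov \cite{BMS} conjectured that the interior of $S_{\beta,1}$ is non-empty for $\beta<\frac{1+\sqrt5}2$ and empty for $\frac{1+\sqrt5}2<\beta<\sqrt3$. We will show that interior points typically persist well beyond the golden ratio, up to the following base.

\begin{definition}\label{def:betaI}
For $M\in\N$ let
\[
\beta_I(M):=\min_{a>0}\Big(\sum_{k=1}^{M+1}k^a\Big)^{1/(1+a)}.
\]
\end{definition}

Comparing the sum with an integral, and taking $a=1$, gives
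\[
e^{-1/e}(M+1)\le\beta_I(M)\le\sqrt{\#\Omega_M}.
\]
Here $e^{-1/e}\approx0.692$, while $\sqrt{\#\Omega_M}/M\to1/\sqrt2\approx0.707$. Some values are listed in Table \ref{tab}.

\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c|c|c|c}
\hline
$M$&1&2&3&4&5\\\hline
$(M+2)/2$&1.5&2&2.5&3&3.5\\\hline
$\beta_I(M)\approx$&1.709&2.407&3.103&3.798&4.491\\\hline
$\sqrt{\#\Omega_M}\approx$&1.732&2.449&3.162&3.873&4.583\\\hline
\end{tabular}
\caption{The last base without holes, the base $\beta_I(M)$, and the volume bound.}\label{tab}
\end{table}

Our main result is the following.

\begin{theorem}\label{th:main}
For every $M\ge1$ there is an open subset of $(1,\beta_I(M))$ of full Lebesgue measure on which the following statements hold.
\begin{enumerate}[{\rm(i)}]
\item $S_{\beta,M}$ is the closure of its interior;
\item $S_{\beta,M}$ has a dense subset $V$, open in $\R^2$, each point of which has a continuum of codings;
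\item $S_{\beta,M}\setminus V$ has upper box dimension less than $2$. In particular, so do $U_{\beta,M}$ and $\partial S_{\beta,M}$.
\end{enumerate}
\end{theorem}

Thus the first half of the conjecture in \cite{BMS} holds on an open set of full measure, and the second half fails for almost every $\beta\in(\frac{1+\sqrt5}2,1.7087)$. By Theorem \ref{th:BMS} (ii), exceptional bases do exist. The real bases between $\beta_I(M)$ and $\sqrt{\#\Omega_M}$ are not settled here. This gap closes when a rotation is allowed.

\begin{theorem}\label{th:complex}
Let $D\subset\C$ be finite, for instance $D=\Omega_M$. For an open set of full area in $\{\beta\in\C:1<|\beta|<\sqrt{\#D}\}$, the set $S_{\beta,D}=\{\sum_{i\ge1}d_i\beta^{-i}:d_i\in D\}$ has the properties {\rm(i)--(iii)} of Theorem \ref{th:main}.
\end{theorem}

The bound $\sqrt{\#D}$ is sharp by the volume count. Positive area in this region is due to \cite{SS}. For two digits, interior points were found in \cite{SX,HS} for non-real bases with $|\beta|<2^{1/4}$.

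Both theorems come from one statement. Let $\K=\R$ or $\C$, and write $\|x\|=|x|$ on $\R$ and $\|x\|=|x|^2$ on $\C$. A \emph{base} is a number $\beta>1$ if $\K=\R$, and a non-real number with $|\beta|>1$ if $\K=\C$. For a word $w=w_1\ldots w_n$ over $\K^d$ put $f_{\beta,w}=f_{\beta,w_1}\circ\cdots\circ f_{\beta,w_n}$. We call a base \emph{recurrent} for a finite set $D\subset\K^d$ if there are $n\in\N$ and a non-empty bounded open set $R\subset\K^d$ such that
\begin{equation}\label{eq:recurrent}
\text{each point of $\overline R$ lies in $f_{\beta,w}(R)$ for at least two words $w\in D^n$.}
\end{equation}
With $H$ denoting Shannon entropy, set
\begin{equation}\label{eq:q}
\log q(D):=\max_\xi\ \min_{1\le k\le d}H(\xi^k\mid\xi^1,\ldots,\xi^{k-1}),
\end{equation}
where $\xi=(\xi^1,\ldots,\xi^d)$ runs over the random elements of $D$.

\begin{theorem}\label{th:general}
Let $D\subset\K^d$ be finite. The recurrent bases form an open set, which contains almost every base with $\|\beta\|<q(D)$.
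\end{theorem}

To find an interior point we must control \emph{every} location in some ball. At scale $\beta^{-n}$ there are $\beta^{2n}$ locations in the plane, but averaging over one real parameter saves only a factor $\beta^{-n}$. We therefore use the parameter once for each coordinate. First we show that the last coordinate satisfies a covering condition like \eqref{eq:recurrent} for a positive proportion of the words in the other coordinates. This finite condition persists on an open set of bases. Inside that set we vary the base again to treat the other coordinates, using only the selected words.

Several ingredients are borrowed. Condition \eqref{eq:recurrent} is a version of the recurrent sets of Moreira and Yoccoz \cite{MY}. The splitting into projection and fibres follows \cite{JP}, and our random models are like those of \cite{SSS}. Transversality comes from \cite{PS,So}, its higher order form is used in \cite{Ho1}, and Step 2 of Lemma \ref{lem:heavy} is a double count in the style of Kaufman \cite{Ka}. Reserving a few digits to obtain Fourier decay is Shmerkin's idea \cite{Sh1}. Apart from standard analysis, the proofs quote only Pl\"unnecke's inequality and the Erd\H os--Kahane theorem.

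In Section \ref{sec:reduction} we reduce the three theorems to a statement about one coordinate, Proposition \ref{prop:key}. Section \ref{sec:trans} constructs transversal subsystems, and Section \ref{sec:balls} bounds their mass on very small balls. Proposition \ref{prop:key} is proved in Section \ref{sec:equi}.

\section{Recurrent bases and reduction to one coordinate}\label{sec:reduction}

We write $\la=1/\beta$, and let $\Lambda\subset\K$ be the set of reciprocals of bases. We will often use the following consequence of Lindel\"of's theorem: a property holds almost everywhere on a set, provided almost every point of that set has a neighbourhood in which it holds almost everywhere.

\begin{lemma}\label{lem:recurrent}
The recurrent bases for $D$ form an open set. If $\K^d$ is $\R^2$ or $\C$ and $\beta$ is recurrent, then the attractor $S$ has the properties {\rm(i)--(iii)} of Theorem \ref{th:main}.
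\end{lemma}

\begin{proof}
The pairs $(x,\beta)$ such that $f_{\beta,w}^{-1}(x)\in R$ for two words $w\in D^n$ form an open set. Since $\overline R$ is compact, \eqref{eq:recurrent} is an open condition on $\beta$.

Starting from $x\in R$ we can apply \eqref{eq:recurrent} indefinitely, with two choices each time. As $R$ is bounded, every resulting sequence is a coding of $x$. So the union $V$ of the sets $f_{\beta,w}(R)$ over all finite words $w$ is an open subset of $S$, and each of its points has a continuum of codings.

Let $x\in S$ and $0<r<\operatorname{diam}S$. Take the shortest prefix $w$ of a coding of $x$ with $\operatorname{diam}f_{\beta,w}(S)<r$. Then $f_{\beta,w}(R)\subset V\cap B(x,r)$ contains a ball of radius $cr$, where $c>0$ is independent of $x$ and $r$. Hence $V$ is dense in $S$, and $S\setminus V$ is uniformly porous. A bounded uniformly porous set in the plane has upper box dimension less than $2$.
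\end{proof}

The digits available in the last coordinate depend on the digits chosen in the others. The next definition describes this situation.

\begin{definition}
A \emph{model} $\M=(L,\Sigma,p,(A_u)_{u\in\Sigma})$ consists of $L\in\N$, a finite set $\Sigma$ of \emph{labels} with a probability vector $p$, and non-empty finite sets of polynomials $A_u\subset\K[\la]$. We put
\[
\rho=\|\la\|^L,\qquad b=\exp\sum_{u\in\Sigma}p_u\log\#A_u,\qquad g(\M)=b^{1/L},
\]
and call $g(\M)$ the \emph{growth} of $\M$. For $\su=u_0\ldots u_{n-1}\in\Sigma^n$ let
\[
A_\su=A_{u_0}+\la^LA_{u_1}+\cdots+\la^{(n-1)L}A_{u_{n-1}}.
\]
A \emph{submodel} of $\M$ is a model $(nL,\Sigma^n,p^n,(A'_\su))$ with $A'_\su\subset A_\su$. For a polynomial $Q$, the model $\M+Q$ is obtained by replacing each $A_u$ by $A_u+\{0,Q\}$.
\end{definition}

A submodel of a submodel is again a submodel. Let $\cP(\M)$ be the family of all series
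\[
P(\la)=\sum_{i=0}^\infty\la^{iL}\big(a_i(\la)-a_i'(\la)\big),\qquad u_i\in\Sigma,\quad a_i,a_i'\in A_{u_i},\quad a_0\ne a_0'.
\]
This is a compact family of holomorphic functions on the unit disc. We call $\M$ \emph{non-degenerate} if $0\notin\cP(\M)$.

\begin{proposition}\label{prop:key}
Let $\M$ be a non-degenerate model, let $Q_1,Q_2$ be non-zero polynomials, and denote the sets of $\M+Q_1+Q_2$ by $\widetilde A_u$. For almost every $\la\in\Lambda$ with $g(\M)\|\la\|>1$ there are an open ball $R\subset\K$ and $\eta>0$ such that, for infinitely many $n$, the words $\su\in\Sigma^n$ for which
\begin{equation}\label{eq:cover}
\text{each point of $\overline R$ lies in $a(\la)+\la^{nL}R$ for at least two $a\in\widetilde A_\su$}
\end{equation}
have $p^n$-measure at least $\eta$.
\end{proposition}

Before proving the proposition we derive the theorems from it.

\begin{proof}[Proof of Theorem \ref{th:general}]
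Openness is part of Lemma \ref{lem:recurrent}. For the induction we allow any finite set $W\subset(\K^d)^L$ of words of a common length in place of $D$. View $w\in W$ as a matrix with rows $w^1,\ldots,w^d\in\K^L$. Define recurrence with $W^n$ in place of $D^n$, and define $L\log q(W)$ by the right side of \eqref{eq:q} with rows in place of coordinates. Fix $1<q<q(W)$. We show by induction on $d$ that almost every base with $\|\beta\|<q$ is recurrent for $W$.

Let $\xi$ be a random element of $W$ attaining $q(W)$. Let $\Sigma$ be the projection of $W$ to the first $d-1$ rows, which is a single point if $d=1$, and let $p$ be the law of the projection of $\xi$. For $u\in\Sigma$ let $W_u=\{v:(u,v)\in W\}$. Then
\[
\sum_up_u\log\#W_u\ge H(\xi^d\mid\xi^1,\ldots,\xi^{d-1})\ge L\log q(W)>0.
\]
So some $W_{u_*}$ contains two different rows $v,v'$. Choose $\ell$ with $q(W)^{\ell/(\ell+2)}>q$, and put $L'=(\ell+2)L$.

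Identify a row $x_1\ldots x_k$ with the polynomial $\sum x_i\la^i$. Consider the model $\M$ of length $L'$ with labels $(\Sigma^\ell,p^\ell)$, in which the label $u_1\ldots u_\ell$ carries the rows $vvv_1\ldots v_\ell$ with $v_i\in W_{u_i}$. Then $g(\M)>q$. The model is non-degenerate, since different blocks involve different powers of $\la$. With $Q_1=v'-v$ and $Q_2=\la^LQ_1$, the sets of $\M+Q_1+Q_2$ consist of last rows of words in $W^{\ell+2}$ lying over $u_*u_*u_1\ldots u_\ell$.

For almost every base $\beta_0$ with $\|\beta_0\|<q$, Proposition \ref{prop:key} gives $R$, $\eta$ and, for infinitely many $n$, a set $V_n\subset\Sigma^{\ell n}$ of measure at least $\eta$ on which \eqref{eq:cover} holds for this model. If $d=1$, this says that $\beta_0$ is recurrent.

Suppose $d\ge2$. Insert $u_*u_*$ before each group of $\ell$ letters in the words of $V_n$, and call the resulting set $V_n'\subset(\K^{d-1})^{L'n}$. We claim that $q(V_n')>q$ for large $n$. Put $H_k=H(\xi^1,\ldots,\xi^k)$. By the law of large numbers we may discard a set of measure $o(1)$ from $V_n$ so that, for each $k<d$, the first $k$ rows of every remaining word have probability $e^{-\ell nH_k+o(n)}$. Condition $p^{\ell n}$ on the remaining set. The first $k$ rows then take at most $e^{\ell nH_k+o(n)}$ values, each with probability at most $2\eta^{-1}e^{-\ell nH_k+o(n)}$. So their entropy is $\ell nH_k+o(n)$. Taking differences gives $q(V_n')\ge q(W)^{\ell/(\ell+2)}-o(1)$, as claimed.

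Fix such an $n$. As in Lemma \ref{lem:recurrent}, the finitely many conditions \eqref{eq:cover} persist for $\beta$ near $\beta_0$. By the induction hypothesis almost every such $\beta$ is recurrent for $V_n'$, say with the open set $R'$ and the integer $n'$. Let $(x',x)\in\overline{R'}\times\overline R$. Choose $\su_1,\ldots,\su_{n'}\in V_n'$ with $x'\in f_{\beta,\su_1\ldots\su_{n'}}(R')$. Applying \eqref{eq:cover} to these $n'$ words in turn gives at least two last rows $\mathbf v$ over $\su_1\ldots\su_{n'}$ with $x\in f_{\beta,\mathbf v}(R)$. Thus $\beta$ is recurrent for $W$, with the open set $R'\times R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:complex}]
For $D\subset\C$ we have $q(D)=\#D$. So, by Theorem \ref{th:general} and Lemma \ref{lem:recurrent}, it remains to check that $q(\Omega_M)\ge\beta_I(M)$ for $\Omega_M\subset\R^2$.

Let $\Theta(a)=\log\sum_{k=1}^{M+1}k^a$. The function $\Theta(a)/(1+a)$ tends to $\log(M+1)$ at $0$ and at $\infty$, and is smaller at $1$. So it has a minimum point $a>0$, and there $\Theta'(a)=\Theta(a)/(1+a)=\log\beta_I(M)$. Let $\xi^1=M+1-k$ with probability $k^ae^{-\Theta(a)}$, and given this let $\xi^2$ be uniform on $\{0,\ldots,k-1\}$. Then $H(\xi^2\mid\xi^1)=\Theta'(a)$ and $H(\xi^1)=\Theta(a)-a\Theta'(a)$. Both equal $\log\beta_I(M)$.
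\end{proof}

We end this section with conventions for the rest of the paper. A ball of \emph{size} $r$ is a set $\{x\in\K:\|x-y\|\le r\}$; its Lebesgue measure is proportional to $r$. Note that $\|x+y\|\le4\max\{\|x\|,\|y\|\}$. Let $\cC_r$ be the grid of intervals or squares of measure $r$, which we call \emph{cells}. The letter $I$ denotes a closed ball contained in $\Lambda$, and $C$ a constant which may change from line to line.

We write $x\lessapprox y$ if $x\le e^{\ep_nn}y$ for some sequence $\ep_n\to0$ that is independent of all other indices, words and points involved. In a statement about an individual $\la$, the sequence may depend on $\la$. Two simple facts will be used repeatedly.
\begin{enumerate}[(F1)]
\item The ball $I$ splits into $O(n^2)$ pieces of diameter at most $1/n$. On each piece $\rho^i$ is constant up to a bounded factor, for all $0\le i\le2n$.
\item If $\varphi_n\ge0$ and $\int\varphi_n\,d\la\lessapprox1$, then $\varphi_n(\la)\lessapprox1$ for almost every $\la$. This follows from the Borel--Cantelli lemma, and remains true with polynomially many functions for each $n$.
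\end{enumerate}

\section{Transversal submodels}\label{sec:trans}

Write $J^kP=(P,P',\ldots,P^{(k)})$ and $\|J^kP\|=\max_{i\le k}\|P^{(i)}\|$. A model is \emph{$k$-transversal} at $\la$ if $J^kP(\la)\ne0$ for all $P\in\cP(\M)$. By compactness, this is an open condition on $\la$. The models of Section \ref{sec:reduction} need not be $1$-transversal. We show in this section that they have large submodels which are.

\begin{proposition}\label{prop:trans}
Let $\M$ be non-degenerate and let $Q$ be a non-zero polynomial. For almost every $\la\in\Lambda$ with $g(\M)\|\la\|>1$, the model $\M+Q$ has a submodel $\M'$ which is $1$-transversal at $\la$ and satisfies $g(\M')\|\la\|>1$.
\end{proposition}

The proof needs three lemmas. By Leibniz' rule we have, uniformly on $I$,
\begin{equation}\label{eq:leibniz}
C^{-1}(j+1)^{-C}\rho^j\|J^kP\|\le\|J^k(\la^{jL}P)\|\le C(j+1)^C\rho^j\|J^kP\|.
\end{equation}

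\begin{lemma}\label{lem:sublevel}
Let $k\ge0$, and let $\M$ be $(k+1)$-transversal on $I$. For all $P\in\cP(\M)$ and $r>0$, the set $\{\la\in I:\|J^kP(\la)\|\le r\}$ can be covered by $C$ balls of size $r$.
\end{lemma}

\begin{proof}
By compactness $\|J^{k+1}P\|\ge2c>0$ on $I$, and we may assume $r\le c$. At a point $\la_1$ of the set we then have $\|P^{(k+1)}(\la_1)\|\ge2c$. Since $P^{(k+2)}$ is uniformly bounded on $I$, there is a constant $c'>0$ such that $\|P^{(k)}(\la)-P^{(k)}(\la_1)\|\ge c\|\la-\la_1\|$ for $\la\in I$ with $|\la-\la_1|\le c'$. So the part of the set within distance $c'$ of $\la_1$ lies in a ball of size $4r/c$.
\end{proof}

For a given $\la$ and a finite set $A$ of polynomials, let $N_r^k(A)$ be the number of cells of the product grid $\cC_r^{k+1}$ which meet $\{J^ka(\la):a\in A\}$.

\begin{lemma}\label{lem:select}
Fix $\la\in\Lambda$ and a model $\M$.
\begin{enumerate}[{\rm(i)}]
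\item If $\M$ is $k$-transversal at $\la$, then $N^k_{\rho^n}(A_\su)\gtrapprox\prod_{i<n}\#A_{u_i}$ for $\su\in\Sigma^n$.
\item If $\liminf_n\frac1{nL}\sum_{\su\in\Sigma^n}p^n(\su)\log N^k_{\rho^n}(A_\su)>\log g$, then some submodel of growth greater than $g$ is $k$-transversal at $\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Two different choices of $(a_0,\ldots,a_{n-1})$ give sums which differ by $\la^{jL}P$, with $j<n$ and $P\in\cP(\M)$. By \eqref{eq:leibniz}, each cell accounts for at most $Cn^C$ choices.

(ii) Let $r_n=Cn^C\rho^n$ be a bound for $\|J^k\sum_{i\ge n}\la^{iL}(a_i-a_i')\|$ at $\la$, valid for all $a_i,a_i'\in\bigcup_uA_u$. Choose $A'_\su\subset A_\su$ maximal subject to $\|J^k(a-a')(\la)\|>r_n$ for all distinct $a,a'\in A'_\su$. The resulting submodel is $k$-transversal at $\la$. By maximality $N^k_{\rho^n}(A_\su)\le Cn^C\#A'_\su$, so its growth exceeds $g$ for large $n$.
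\end{proof}

\begin{lemma}\label{lem:descent}
Let $\M$ be non-degenerate. For almost every $\la$ with $g(\M)\|\la\|>1$ and every $0<g<1/\|\la\|$, some submodel of growth greater than $g$ is $1$-transversal at $\la$.
\end{lemma}

\begin{proof}
It suffices to fix $g$ and a ball $I$ on which $g<1/\|\la\|<g(\M)$. Let $G_k$ be the set of interior points of $I$ at which some submodel of growth greater than $g$ is $k$-transversal. The compact sets $\{(P,\la)\in\cP(\M)\times I:J^kP(\la)=0\}$ decrease with $k$ and have empty intersection. Hence $G_k$ is the whole interior of $I$ for large $k$. We show that $G_{k+1}\setminus G_k$ is null for each $k\ge1$.

Let $\M'$ be a submodel of growth greater than $g$ which is $(k+1)$-transversal on a ball $I'\subset I$. In the rest of this proof $L,b,\rho,A_u$ refer to $\M'$. Then $\vartheta:=\min\{b,1/\rho\}>g^L$ on $I'$. Almost every sequence of labels satisfies
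\begin{equation}\label{eq:LLN}
\prod_{i<n}\#A_{u_i}=b^ne^{o(n)}.
\end{equation}
Fix such a sequence. Choose two elements of $\prod_{i<n}A_{u_i}$ uniformly and independently, and let $c_n(\la)$ be the probability that the $k$-jets of their sums lie in the same cell of $\cC_{\rho^n}^{k+1}$.

The two elements agree in the first $j$ places with probability $\lessapprox b^{-j}$. If they first differ at $j<n$, their sums differ by $\la^{jL}P$ with $P\in\cP(\M')$. By \eqref{eq:leibniz}, a common cell then forces $\|J^kP(\la)\|\le Cn^C\rho^{n-j}$. By Lemma \ref{lem:sublevel} and (F1), the integral of $\rho^{-(n-j)}$ over this set of $\la\in I'$ is $\lessapprox1$. Since $\vartheta^n\le b^j\rho^{-(n-j)}$, summing over $j\le n$ gives $\int_{I'}\vartheta^nc_n\,d\la\lessapprox1$. By the Cauchy--Schwarz inequality and (F2),
\[
N^k_{\rho^n}(A_{u_0\ldots u_{n-1}})\ge1/c_n(\la)\gtrapprox\vartheta^n\quad\text{for almost every }\la\in I'.
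\]
Fubini's theorem and Fatou's lemma now give the hypothesis of Lemma \ref{lem:select} (ii) for almost every $\la\in I'$. So almost all of $I'$ lies in $G_k$.
\end{proof}

Lemma \ref{lem:descent} falls just short of the growth $1/\|\la\|$. We use $Q$ to cross this value. Write $hB$ for the $h$-fold sumset $B+\cdots+B$. Pl\"unnecke's inequality \cite[Section 6.5]{TV} states that non-empty finite subsets of an abelian group satisfy
\begin{equation}\label{eq:plunnecke}
\#(A+B)\ge(\#A)^{1-1/h}\,\big(\#(hB)\big)^{1/h}.
\end{equation}
Rounding to the grid shows that \eqref{eq:plunnecke} also holds with $N_r^1$ in place of $\#$, up to a constant factor depending only on $h$.

\begin{proof}[Proof of Proposition \ref{prop:trans}]
Fix $\la$ as in Lemma \ref{lem:descent}. We may assume that $Q(\la)\ne0$, and that $\la^L\notin\R$ if $\K=\C$. Consider the sets of polynomials $B_n=\sum_{i<n}\la^{iL}\{0,Q\}$. We claim that for some $h\ge2$,
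\begin{equation}\label{eq:hB}
N^1_{\rho^n}(hB_n)\gtrapprox\rho^{-2n}.
\end{equation}

Multiplication by $\la^L$ acts on $1$-jets as the linear map $T(x,y)=(\la^Lx,\la^Ly+L\la^{L-1}x)$. The vector $e=J^1Q(\la)$ is not an eigenvector of $T$, so a polynomial in $T$ annihilates $e$ only if it has a double root at $\la^L$. It follows that $e,Te,T^2e,T^3e$ span $\K^2$ over $\R$. Hence there are a ball $O\subset\K^2$ and a finite set $G$ of integer combinations of these vectors with $T^{-4}O\subset G+O$. Iteration gives
\[
T^{-4}O\subset G+T^4G+\cdots+T^{4(i-1)}G+T^{4(i-1)}O.
\]
For large $h$, the set $G$ lies in a translate of the set of $1$-jets of $hB_4$. Take $i=\lfloor n/4\rfloor$. Then $T^{4(i-1)}O$ meets $\lessapprox1$ cells of $\cC_{\rho^n}^2$ by \eqref{eq:leibniz}, while $T^{-4}O$ meets at least $C^{-1}\rho^{-2n}$ of them. This proves \eqref{eq:hB}.

Now choose $g<1/\|\la\|$ with $g^{1-1/h}\|\la\|^{-2/h}>1/\|\la\|$. Lemma \ref{lem:descent} gives a submodel of $\M$ of growth greater than $g$ which is $1$-transversal at $\la$. Let $\ell L$ be its length and $A'_\su$ its sets. Adding $B_\ell$ to each of these sets gives a submodel $\M_1$ of $\M+Q$, whose sets after $n$ steps are $A'_\su+B_{\ell n}$, $\su\in(\Sigma^\ell)^n$. By \eqref{eq:plunnecke}, \eqref{eq:hB} and Lemma \ref{lem:select} (i),
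\[
\liminf_{n\to\infty}\frac1{n\ell L}\sum_\su p^{\ell n}(\su)\log N^1_{\rho^{\ell n}}(A'_\su+B_{\ell n})\ge\log\big(g^{1-1/h}\|\la\|^{-2/h}\big)>\log\frac1{\|\la\|}.
\]
Lemma \ref{lem:select} (ii), applied to $\M_1$, completes the proof.
\end{proof}

\section{Mass of small balls}\label{sec:balls}

In this section $\M$ is a model which is $1$-transversal on $I$ and satisfies $b\rho>1$ there. We fix a sequence of labels satisfying \eqref{eq:LLN} and a polynomial $Q$. Let $a_i$ be uniform in $A_{u_i}$, and let $\epsilon_i$ equal $1$ with probability $1/3$ and $0$ otherwise, all independently. For $0\le j\le n$ define the random variables
\[
X_{j,n}=\sum_{i=j}^{n-1}\la^{(i-j)L}a_i(\la),\qquad Y_{j,n}=Q(\la)\sum_{i=j}^{n-1}\la^{(i-j)L}\epsilon_i,\qquad Z_{j,n}=X_{j,n}+Y_{j,n}.
\]
They are uniformly bounded. For $0\le m\le n$ put
\[
F_X(j,n,m;y)=\rho^{-(n-j)}\,\mathbb P\big(\|X_{j,n}-y\|\le\rho^{n-j+m}\big),\qquad F_X(j,n,m)=\sup_yF_X(j,n,m;y),
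\]
and define $F_Z$ in the same way. Thus $m$ counts the levels below the natural scale of the sum. We aim at the following bounds, which hold at all points $y$.

\begin{proposition}\label{prop:balls}
Let $Q\ne0$. For almost every $\la\in I$ the following statements hold.
\begin{enumerate}[{\rm(i)}]
\item $F_X(j,n,0)\lessapprox1$;
\item For each $\ga\in(0,1)$ there is $c>0$ such that $F_Z(j,n,m)\lessapprox\rho^{\ga m}$ for $m\le c(n-j)$.
\end{enumerate}
\end{proposition}

For a single label and $\K=\R$, part (i) follows from Shmerkin's theorem \cite{Sh2}. It is part (ii) that produces interior points. We prove both by improving, step by step, the hypothesis
\begin{equation}\label{eq:tau}
F_X(j,n,0)\lessapprox\rho^{-\tau(n-j)}\qquad(0\le j\le n),
\end{equation}
which is trivial for $\tau=1$. First we show that a sum can be concentrated below its natural scale only in few places.

\begin{lemma}\label{lem:heavy}
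Let $\tau\in[0,1]$, $\ga\in[0,1)$ and $\ep\in(0,1)$, and let $K$ be a sufficiently large integer. For almost every $\la\in I$ satisfying \eqref{eq:tau}, the set
\[
E_{n,m}=\set{y:\ \rho^{\tau Km}F_X(n-Km,n,m;y)\ge\rho^{\ga m}},\qquad0\le Km\le n,
\]
meets $\lessapprox\rho^{-(\ga-\tau+\ep)Km}$ cells of $\cC_{\rho^{Km}}$.
\end{lemma}

\begin{proof}
Put $t=Km$ and $j=n-t$. Since $E_{n,m}$ is uniformly bounded, it meets at most $C\rho^{-t}$ cells. For $m\le\eta n$ this gives the assertion up to a factor $C\rho^{-2K\eta n}$. As $\eta>0$ is arbitrary, we may fix $\eta$ and assume that $m\ge\eta n$ and that $n$ is large. By Egorov's theorem we may also restrict $\la$ to a measurable set $\Gamma\subset I$ on which \eqref{eq:tau} holds uniformly. All estimates in Steps 1 and 2 are uniform on $\Gamma$.

Let $\cW_{i,k}=A_{u_i}\times\cdots\times A_{u_{k-1}}$, and write $X^w_{i,k}$ for the value of $X_{i,k}$ at a word $w$. Put $\theta=b\rho^{1-\tau}$, so that $\theta\ge\min_Ib\rho>1$. By \eqref{eq:LLN} and \eqref{eq:tau}, for $i\le k\le n$ and all $y$,
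\begin{equation}\label{eq:count}
\#\set{w\in\cW_{i,k}:\|X^w_{i,k}-y\|\le C\rho^{k-i}}\lessapprox\theta^{k-i}.
\end{equation}

\emph{Step 1. A point of $E_{n,m}$ gives many bad words.} For $y\in E_{n,m}$ let
\[
T(y)=\set{w\in\cW_{j,n}:\|X^w_{j,n}-y\|\le\rho^{t+m}}.
\]
For $z\in T(y)$ and $j\le i\le n$, let $T_i(z)$ be the number of $w\in T(y)$ which agree with $z$ in all places before $i$. Put $\kappa_i(z)=T_i(z)\theta^{-(n-i)}$. Then $\kappa_j\gtrapprox\rho^{\ga m}$ and $\kappa_n=1$.

Let $j\le i<k\le n$. By \eqref{eq:count}, the words of $T(y)$ with given entries before $i$ have at most $\Xi\lessapprox\theta^{k-i}$ different continuations in $\cW_{i,k}$. So the proportion of $z\in T(y)$ with $T_k(z)<T_i(z)/(2n^2\Xi)$ is at most $1/(2n^2)$. Hence at least half of the words $z\in T(y)$ satisfy
\begin{equation}\label{eq:monotone}
\kappa_k(z)\gtrapprox\kappa_i(z)\gtrapprox\rho^{\ga m}\quad\text{for all }j\le i\le k\le n.
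\end{equation}

Fix such a word $z$. Let $\ell=\lceil\ep m/8\rceil$ and $i_r=j+r(m+\ell)$ for $0\le r<\lfloor K/(1+\ep/4)\rfloor$. Then $i_r+\ell+m\le n$. Call $r$ \emph{idle} if $T_{i_r+\ell}(z)>T_{i_r}(z)/2$, in which case $\kappa_{i_r+\ell}\ge\theta^\ell\kappa_{i_r}/2$. If there are $r_0$ idle indices, then at most $K+1$ applications of \eqref{eq:monotone} give
\[
1=\kappa_n\gtrapprox\theta^{\ell r_0}\rho^{m}.
\]
Since $m\ge\eta n$, for large $n$ this bounds $r_0$ by a constant depending only on $\ep$, $\M$ and $I$. So, if $K$ is large, at least $s:=\lceil(1-\ep/2)K\rceil$ indices are not idle. For each of them there is $k\in[i_r,i_r+\ell)$ with
\[
T_k(z)-T_{k+1}(z)\ge\frac{T_{i_r}(z)}{2\ell}\ge e^{-\ep_nn}\rho^{\ga m}\theta^{n-k},
\]
where $\ep_n\to0$ is a sequence that we now fix.

Say that a word $z\in\cW_{j,n}$ is \emph{crowded at $k$} if at least $e^{-\ep_nn}\rho^{\ga m}\theta^{n-k}$ words $w\in\cW_{k,n}$ satisfy
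\begin{equation}\label{eq:crowded}
w_k\ne z_k\quad\text{and}\quad\|X^w_{k,n}-X^z_{k,n}\|\le4\rho^{n-k+m}.
\end{equation}
Call $z$ \emph{bad} if it is crowded at $s$ places in $[j,n)$ with mutual distances at least $m$. These notions depend on $\la$ but not on $y$. We have shown that at least half of the words in $T(y)$ are bad.

\emph{Step 2. A given word is bad for few parameters.} Fix $z\in\cW_{j,n}$ and one of the pieces in (F1). Let $\rho_0,\theta_0$ be the values of $\rho,\theta$ at a point of this piece. Let $\Gamma_k$ be the set of $\la\in\Gamma$ in the piece for which $z$ is crowded at $k$.

Consider a ball $O$ of size $\rho_0^{n-k}$ containing a point $\la_*\in\Gamma_k$. Suppose $w$ satisfies \eqref{eq:crowded} for some $\la\in O\cap\Gamma_k$. The polynomial $P_w=X^w_{k,n}-X^z_{k,n}$ belongs to $\cP(\M)$, and so has uniformly bounded derivative on $I$. Thus $\|P_w(\la_*)\|\le C\rho_0^{n-k}$. By \eqref{eq:count} at $\la_*$, there are $\lessapprox\theta_0^{n-k}$ such words $w$. By Lemma \ref{lem:sublevel}, each of them satisfies \eqref{eq:crowded} in at most $C$ cells of measure $\rho_0^{n-k+m}$. On the other hand, each point of $\Gamma_k$ needs $\gtrapprox\rho_0^{\ga m}\theta_0^{n-k}$ words. Therefore $O\cap\Gamma_k$ meets $\lessapprox\rho_0^{-\ga m}$ of these cells.

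Consequently, suppose a set is covered by balls of a common size at least $\rho_0^{n-k}$ whose sizes add up to $v$. Then its intersection with $\Gamma_k$ is covered by balls of size $\rho_0^{n-k+m}$ whose sizes add up to $\lessapprox\rho_0^{(1-\ga)m}v$. Let $k_1>\cdots>k_s$ have gaps at least $m$. Starting from the unit ball and applying this $s$ times, we see that $\Gamma_{k_1}\cap\cdots\cap\Gamma_{k_s}$ has measure $\lessapprox\rho_0^{(1-\ga)sm}$.

\emph{Step 3. Counting cells.} Let $\pi_{n,m}(\la)$ be the proportion of bad words in $\cW_{j,n}$. Sum the last bound over the at most $n^s$ choices of places and over the pieces, and average over $z$. This gives $\int_\Gamma\rho^{-(1-\ga)sm}\pi_{n,m}\,d\la\lessapprox1$. By (F2), $\pi_{n,m}\lessapprox\rho^{(1-\ga)sm}$ for almost every $\la\in\Gamma$.

Choose one point $y\in E_{n,m}$ in each cell of $\cC_{\rho^t}$ that meets $E_{n,m}$. Each word belongs to at most $C$ of the sets $T(y)$, and each $T(y)$ has proportion at least $\rho^{(1-\tau)t+\ga m}$ in $\cW_{j,n}$. By Step 1 the number of cells is
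\[
\lessapprox\rho^{(1-\ga)sm-(1-\tau)t-\ga m}\le\rho^{-(\ga-\tau+\ep/2+1/K)t}.
\]
Taking $K\ge2/\ep$ completes the proof.
\end{proof}

Next we show that the earlier digits rarely lead into $E_{n,m}$. For a random variable $Y$, let $\widehat Y$ be the Fourier transform of its law. We use the standard consequence of Plancherel's theorem that every finite measure $\nu$ on $\K$ satisfies
\begin{equation}\label{eq:plancherel}
C^{-1}\sum_{\omega\in\cC_r}\nu(\omega)^2\le r\int_{\|\xi\|\le1/r}|\widehat\nu(\xi)|^2\,d\xi\le C\sum_{\omega\in\cC_r}\nu(\omega)^2.
\end{equation}
In the next lemma $Q=0$ is allowed.

\begin{lemma}\label{lem:boot}
Let $\tau\in[0,1]$ and $\de\ge0$ with $\tau+\de>0$, and let $\ga\in[0,1)$. There is $c\in(0,1]$ such that, for almost every $\la\in I$ satisfying \eqref{eq:tau} and
\begin{equation}\label{eq:decay}
|\widehat{Y_{0,t}}(\xi)|\le C_\la(1+\|\xi\|)^{-\de}\quad\text{for all }t\ge0\text{ and }\|\xi\|\le\rho^{-t},
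\end{equation}
we have
\begin{equation}\label{eq:boot}
F_Z(j,n,m)\lessapprox\rho^{-\tau(n-j)+\ga m}\quad\text{for }m\le c(n-j).
\end{equation}
\end{lemma}

\begin{proof}
For $\ga=0$ we may take $c=1$, since $F_Z(j,n,m)\le F_X(j,n,0)$. It suffices to pass from $\ga$ to any $\ga'$ with $\ga<\ga'<\min\{1,\ga+2\de+\tau\}$, because finitely many such steps reach every value below $1$.

Suppose \eqref{eq:boot} holds for $\ga$ and $c$. Choose $\ep\in(0,1)$ with
\begin{equation}\label{eq:gap}
\min\{1,\ga+2\de\}+\tau-\ga'\ge2\ep.
\end{equation}
Take $K\ge2/\ep$ and the sets $E_{n,m}$ from Lemma \ref{lem:heavy}, applied to $\tau,\ga',\ep$. Put $c'=c/(K+cK)$. Let $m\le c'(n-j)$, $t=Km$ and $k=n-t$. Then $t\le c(k-j)$.

Fix $x\in\K$. Let $\nu$ be $\rho^{-(1-\tau)(k-j)}$ times the law of $\la^{-(k-j)L}(x-Z_{j,k})$, restricted to a large fixed ball about the origin. Let $\sigma$ be the convolution of $\nu$ with the law of $-Y_{k,n}$. Since $Z_{j,n}=Z_{j,k}+\la^{(k-j)L}(X_{k,n}+Y_{k,n})$ and the terms are independent and bounded,
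\begin{equation}\label{eq:split}
\rho^{\tau(n-j)}F_Z(j,n,m;x)=\int\rho^{\tau t}F_X(k,n,m;y)\,d\sigma(y).
\end{equation}
By \eqref{eq:boot}, for $0\le i\le t$ every ball of size $\rho^i$ has $\nu$-measure at most $\rho^{\tau(k-j)}F_Z(j,k,i)\lessapprox\rho^{\ga i}$. In particular, $\nu$ and $\sigma$ have total mass $\lessapprox1$. By \eqref{eq:plancherel},
\[
\int_{\|\xi\|\le\rho^{-i}}|\widehat\nu|^2\lessapprox\rho^{(\ga-1)i}\qquad(0\le i\le t).
\]
Using \eqref{eq:decay}, and \eqref{eq:plancherel} once more, we obtain
\[
\sum_{\omega\in\cC_{\rho^t}}\sigma(\omega)^2\lessapprox\rho^t\sum_{i=0}^t\rho^{(\ga+2\de-1)i}\lessapprox\rho^{\min\{1,\ga+2\de\}t}.
\]
The set $E_{n,m}$ meets $\lessapprox\rho^{-(\ga'-\tau+\ep)t}$ of these cells. So the Cauchy--Schwarz inequality and \eqref{eq:gap} give $\sigma(E_{n,m})\lessapprox\rho^{\ep t/2}\le\rho^m$. The integrand in \eqref{eq:split} is $\lessapprox1$ everywhere by \eqref{eq:tau}, and is less than $\rho^{\ga'm}$ outside $E_{n,m}$. Hence the integral is $\lessapprox\rho^{\ga'm}$, uniformly in $x$. This is \eqref{eq:boot} for $\ga'$ and $c'$.
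\end{proof}

To verify \eqref{eq:decay} we use the Erd\H os--Kahane theorem in the following form. For all $\zeta\in\Lambda$ outside a set of Hausdorff dimension zero, the Fourier transform of the law of $\sum_{i\ge0}\epsilon_i\zeta^i$ is $O(|\xi|^{-\de})$ for some $\de>0$. See \cite[Proposition 2.3]{Sh1} for $\K=\R$ and \cite[Theorem D (i)]{SS} for $\K=\C$.

\begin{lemma}\label{lem:EK}
Let $Q\ne0$. For almost every $\la\in I$ there are $\de\in(0,1/2]$ and $C$ such that
\[
|\widehat{Y_{0,t}}(\xi)|\le C(1+\|\xi\|)^{-\de}(1+\rho^t\|\xi\|)^C\quad\text{for all }t\ge0\text{ and }\xi\in\K.
\]
\end{lemma}

\begin{proof}
Taking $\zeta=\la^L$ gives $|\widehat{Y_{0,\infty}}(\xi)|\le C(1+\|\xi\|)^{-\de}$ for almost every $\la$. We have $\widehat{Y_{0,\infty}}(\xi)=\widehat{Y_{0,t}}(\xi)\widehat{Y_{0,\infty}}(\xi')$, where $\|\xi'\|=\rho^t\|\xi\|$. The last term is an infinite product whose $i$-th factor has modulus at least $1/3$ and equals $1+O(|\zeta^i\xi'|)$. So its modulus is at least $C^{-1}(1+\|\xi'\|)^{-C}$.
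\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balls}]
Let $\tau\in[0,1]$ be the least number for which \eqref{eq:tau} holds almost everywhere on $I$. The infimum is attained, by the definition of $\lessapprox$. Suppose $\tau>0$, and apply Lemma \ref{lem:boot} with $Q=0$, $\de=0$ and $\ga=1-\tau/2$. Given $j\le n$, let $m=\lfloor c(n-j)/(1+c)\rfloor$. Conditioning on the last $m$ terms of $X_{j,n}$ gives
\[
F_X(j,n,0)\le\rho^{-m}F_X(j,n-m,m)\lessapprox\rho^{-\tau(n-j)+\tau m/2}.
\]
Since $c$ does not depend on $\la$, this contradicts the minimality of $\tau$. So $\tau=0$, which is (i).

By Lemma \ref{lem:EK}, almost every $\la$ satisfies \eqref{eq:decay} with a rational $\de>0$. Hence (ii) follows from (i) and Lemma \ref{lem:boot} with $\tau=0$ and rational $\ga$.
\end{proof}

\section{Equidistribution and covering}\label{sec:equi}

We keep the setting of Section \ref{sec:balls}, with $Q\ne0$. For $\phi\in C_c^\infty(\K)$ define
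\[
\cL_{j,n}\phi(x)=\rho^{-(n-j)}\,\mathbb E\,\phi\big(\la^{-(n-j)L}(x-Z_{j,n})\big).
\]
These operators preserve integrals, and $\cL_{j,n}=\cL_{j,k}\cL_{k,n}$ for $j\le k\le n$. The next lemma says that the rescaled remainders of a point $x$ become equidistributed, uniformly in $x$.

\begin{lemma}\label{lem:equi}
For almost every $\la\in I$ there is a continuous function $\Phi\ge0$ with $\int\Phi=1$ such that $\cL_{0,n}\phi\to\Phi\int\phi$ uniformly, for every $\phi\in C_c^\infty(\K)$.
\end{lemma}

\begin{proof}
Fix $\la$ and $\de$ as in Proposition \ref{prop:balls} and Lemma \ref{lem:EK}. Let $c$ correspond to $\ga=1-\de/2$. We claim that
\begin{equation}\label{eq:claim}
\sup|\cL_{0,n}\psi|\text{ decays exponentially in $n$ if }\psi\in C_c^\infty(\K)\text{ and }\textstyle\int\psi=0.
\end{equation}
Put $m=\lfloor cn/(1+c)\rfloor$, $k=n-m$ and $\chi=\cL_{k,n}\psi$. Then
\[
|\widehat\chi(\xi)|=|\widehat\psi(\xi')|\,|\widehat{Y_{0,m}}(\xi)|\,|\widehat{X_{k,n}}(\xi)|,\qquad\text{where }\|\xi'\|=\rho^m\|\xi\|.
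\]
The function $\widehat\psi$ decays rapidly, and it is $O(\|\xi'\|^\de)$ near the origin because $\widehat\psi(0)=0$. So Lemma \ref{lem:EK} yields
\[
|\widehat\chi(\xi)|\le C\rho^{\de m}(1+\rho^m\|\xi\|)^{-1}|\widehat{X_{k,n}}(\xi)|.
\]
By Proposition \ref{prop:balls} (i), the variable $X_{k,n}$ lies in any cell of measure at most $\rho^m$ with probability $\lessapprox\rho^m$. By \eqref{eq:plancherel}, the integral of $|\widehat{X_{k,n}}|^2$ over $\{\|\xi\|\le\rho^{-m-i}\}$ is therefore $\lessapprox\rho^{-i}$, uniformly in $i\ge0$. Summing over $i$ gives
\[
\int|\chi|^2\lessapprox\rho^{2\de m}.
\]

The derivatives of $\psi$ also have integral zero. So the same bound holds for the functions $|\la|^{|\alpha|mL}\partial^\alpha\chi$ with $|\alpha|\le2$. The cells of $\cC_{\rho^m}$ have side $|\la|^{mL}$, and the Sobolev inequality on each of them gives $\sum_\omega\sup_\omega|\chi|^2\lessapprox\rho^{(2\de-1)m}$. The support of $\chi$ meets $O(\rho^{-m})$ cells, whence $\sum_\omega\sup_\omega|\chi|\lessapprox\rho^{(\de-1)m}$. Since $m\le ck$, Proposition \ref{prop:balls} (ii) shows that for every $x$,
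\[
|\cL_{0,n}\psi(x)|=|\cL_{0,k}\chi(x)|\le CF_Z(0,k,m)\sum_{\omega\in\cC_{\rho^m}}\sup_\omega|\chi|\lessapprox\rho^{\de m/2}.
\]
This proves \eqref{eq:claim}.

Now take $\phi_0\in C_c^\infty(\K)$ with $\phi_0\ge0$ and $\int\phi_0=1$. We have
\[
\cL_{0,n+1}\phi_0-\cL_{0,n}\phi_0=\cL_{0,n}(\cL_{n,n+1}\phi_0-\phi_0).
\]
The function in parentheses has integral zero and depends only on the label $u_n$, so it ranges over a finite set. By \eqref{eq:claim}, $\cL_{0,n}\phi_0$ converges uniformly to a continuous $\Phi\ge0$. The supports are uniformly bounded, so $\int\Phi=1$. For general $\phi$, apply \eqref{eq:claim} to $\phi-\phi_0\int\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\M$ now be the model in the statement. By Proposition \ref{prop:trans}, almost every $\la_0$ with $g(\M)\|\la_0\|>1$ is the centre of a ball $I$ on which some submodel $\M'$ of $\M+Q_1$ satisfies the assumptions of Section \ref{sec:balls}. It suffices to prove the proposition for almost every $\la\in I$.

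Let $\ell L$ be the length of $\M'$, and apply Lemma \ref{lem:equi} to $\M'$ with $Q=Q_2$ and a sequence of labels satisfying \eqref{eq:LLN}. Every value of $Z_{0,n}$ has the form $a(\la)$ with $a\in\widetilde A_\su$, where $\su\in\Sigma^{\ell n}$ is the initial word of the sequence. Choose an open ball $R$ with rational centre and radius such that $\Phi>0$ on $\overline R$. Take non-zero test functions $\phi_1,\phi_2\ge0$ with disjoint supports in $R$. For all large $n$, both $\cL_{0,n}\phi_1$ and $\cL_{0,n}\phi_2$ are positive on $\overline R$. Thus \eqref{eq:cover} holds for the initial words of length $\ell n$, for all $n$ beyond some $n_0$.

For fixed $R$ and $n_0$, this last property defines a Borel set of pairs consisting of a label sequence and a parameter. By Fubini's theorem, for almost every $\la\in I$, almost every label sequence has the property for some $R$ and $n_0$. There are only countably many pairs $(R,n_0)$, so one of them serves a set of sequences of measure $\eta>0$. This proves the proposition, and with it Theorems \ref{th:main}--\ref{th:general}.
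\end{proof}

\end{document}
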